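\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Id}{\mathsf{I}}
\newcommand{\tB}{\widetilde\Box}
\newcommand{\dv}{\operatorname{div}}

\title{Global Newtonian limit for the Einstein--Vlasov System\\ without Symmetry or Smallness}
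\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider any smooth, compactly supported solution of the gravitational Vlasov--Poisson system whose density is $O(t^{-2-\gamma})$ for some $\gamma>0$. No symmetry or smallness is assumed. We prove that for every large speed of light $c$ the Einstein--Vlasov system with the same initial distribution has a future geodesically complete, asymptotically flat solution. Its particle velocities and rescaled density differ from the Newtonian ones by $O(1/c^2)$, uniformly for $0\le t<\infty$. The scattering data converge at the same rate. To our knowledge this is the first justification of Newtonian gravity as the limit of general relativity for all time, for asymptotically flat systems without symmetry.
\end{abstract}

\section{Introduction}

In general relativity, particles that interact only through their common gravitational field obey the Einstein--Vlasov system
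\begin{equation}\label{EV}
\mathrm{Ric}(g)-\tfrac12\,\mathrm{Scal}(g)\,g=8\pi T[f_c],\qquad \pa_tf_c+c^2\{f_c,\HH\}=0 .
\end{equation}
Here $g$ is the metric, $f_c$ is the density on phase space, and $\HH$ generates the geodesic flow. The definitions are in Section \ref{notation}. In Newton's theory the same particles obey the Vlasov--Poisson system
\begin{equation}\label{VP}
\pa_tf+p\cdot\nabla_xf-\nabla U\cdot\nabla_pf=0,\qquad U=-|x|^{-1}*\rho,\qquad \rho=\int_{\R^3}f\,dp .
\end{equation}
Formally \eqref{VP} is the limit of \eqref{EV} as $c\to\infty$. We ask whether a Newtonian solution predicts the entire future of the corresponding spacetime.

\subsection{History}
Classical solutions of \eqref{VP} are global, by Pfaffelmoser \cite{Pf} and Lions and Perthame \cite{LP}. For small data, Bardos and Degond \cite{BD} had shown in 1985 that $\rho=O(t^{-3})$. For \eqref{EV}, Choquet-Bruhat \cite{CB} proved local existence in 1971. Large solutions may collapse, so global results need a restriction on the data.

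In spherical symmetry, global solutions were constructed by Rein and Rendall \cite{RR1} for small data, and by Andr\'easson, Kunze and Rein \cite{AKR} for outgoing matter. Without symmetry, the stability of Minkowski space in vacuum is due to Christodoulou and Klainerman \cite{CK}. Lindblad and Rodnianski \cite{LR} gave a proof in wave coordinates. It was extended to \eqref{EV} by Lindblad and Taylor \cite{LT}, by Fajman, Joudioux and Smulevici \cite{FJS}, and by Wang \cite{Wa}.

The Newtonian limit of \eqref{EV} was proved locally in time by Rein and Rendall \cite{RR2} in spherical symmetry, and by Rendall \cite{Re} in 1994 without symmetry. Oliynyk \cite{Ol} treated perfect fluids, also locally in time. Liu and Oliynyk \cite{LO} obtained a global limit for cosmological fluids, where a positive cosmological constant drives an exponential expansion.

On flat spacetime more is known. After the local theorem of Calogero \cite{Ca}, Strain \cite{St} constructed global solutions of the relativistic Boltzmann equation near vacuum, uniformly in $c$. He proved convergence at the rate $1/c^{2-\epsilon}$ on every bounded time interval. He also pointed out that the earlier Newtonian limits for kinetic equations, including \cite{Re}, came with no global existence theorem for large $c$. Recently Cao and Li \cite{CL} proved stability of vacuum for the Vlasov--Maxwell--Boltzmann system uniformly in $c$. Hong and Pankavich \cite{HP} proved convergence of small scattering states for the Vlasov equation with short-range potentials.

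\subsection{Notation}\label{notation}
Newton's constant is $1$, and
\[
\e=1/c,\qquad \tau=x^0=1+ct,\qquad R=1+t,\qquad r=|x|,\qquad q=r-\tau,\qquad \sigma=\tau+r .
\]
Thus $R\le\tau\le R/\e$. We write $\langle s\rangle=1+|s|$, $q_\pm=\max(\pm q,0)$ and $\pa=(\pa_\tau,\nabla)$. A dot means $d/dt$. In the coordinates $(\tau,x)$ let
\[
m=\mathrm{diag}(-1,1,1,1),\qquad \Id=\mathrm{diag}(1,1,1,1),\qquad h=g-m,\qquad H=g^{-1}-m^{-1}.
\]

For $\xi\in\R^3$ define $\xi_0=-\HH(h,\xi)$ by $g^{\mu\nu}\xi_\mu\xi_\nu=-1$ and $\xi^0>0$. The function $\HH$ is smooth, and
\begin{equation}\label{ham}
\HH=1+\tfrac12|\xi|^2-\tfrac12h_{00}-h_{0i}\xi_i+O(|\xi|^4+|h||\xi|^2+|h|^2).
\end{equation}
In \eqref{EV} we set $\xi=\e p$, $\{u,v\}=\nabla_xu\cdot\nabla_pv-\nabla_pu\cdot\nabla_xv$, and
\[
T_{\mu\nu}=\e^2\int_{\R^3} f_c\,\frac{\xi_\mu\xi_\nu}{\xi^0\sqrt{-\det g}}\,dp,\qquad \rho_c=\int_{\R^3} f_c\,dp .
\]
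The characteristics starting from $z\in\R^6$ are $(X_c,P_c)(t,z)$ for \eqref{EV} and $(X,P)(t,z)$ for \eqref{VP}. Both flows are symplectic. The velocities are $V_c=\dot X_c$ and $V=\dot X=P$. We write $\ddot X_c=\mathsf a_c(t,X_c,V_c)$, where
\begin{equation}\label{acc}
\mathsf a_c^i(t,x,v)=\e^{-2}\big(\e v^i\Gamma^0_{\alpha\beta}-\Gamma^i_{\alpha\beta}\big)u^\alpha u^\beta,\qquad u=(1,\e v).
\end{equation}
The Newtonian acceleration is $\mathsf a=-\nabla U$.

\subsection*{The equations in wave coordinates}
We impose the gauge condition
\begin{equation}\label{gauge}
g^{\alpha\beta}\big(\pa_\alpha g_{\beta\mu}-\tfrac12\pa_\mu g_{\alpha\beta}\big)=0 .
\end{equation}
With $\tB=g^{\alpha\beta}\pa_\alpha\pa_\beta$ and $\Box=-\pa_\tau^2+\Delta$, Einstein's equations become
\begin{equation}\label{red}
\tB h=F+\T,\qquad\text{that is,}\qquad \Box h=\NN+\T,\quad \NN=F-H^{\alpha\beta}\pa_\alpha\pa_\beta h,
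\end{equation}
where $\T=-16\pi(T-\frac12g\operatorname{tr}_gT)$. We use the following structure from \cite{LR}. The term $F$ is quadratic in $\pa h$, with coefficients smooth in $h$. With these coefficients frozen at $h=0$, it is a sum of contractions of $\pa h\otimes\pa h$ with $m^{-1}\otimes m^{-1}$, and it equals
\begin{equation}\label{weaknull}
\mathcal P(\pa_\mu h,\pa_\nu h)+\text{standard null forms},\qquad
\mathcal P(k,k')=\tfrac14\operatorname{tr}_mk\,\operatorname{tr}_mk'-\tfrac12k^{\alpha\beta}k'_{\alpha\beta}.
\end{equation}

We also use the standard local theory \cite{CB,Ri,LT}. Smooth data satisfying the constraints and \eqref{gauge}, with $f_0$ compactly supported, have a unique smooth local solution of \eqref{red} and the Vlasov equation. This solution satisfies \eqref{gauge} and \eqref{EV}. It continues while $h$ stays small, the support of $f_c$ stays bounded, and the $C^{10}$ norms of $h$ and $f_c$ stay bounded. The weighted Sobolev norms used below remain finite and continuous in time.

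\section{Statement of the Main Results}

Fix $0\le f_0\in C_c^\infty(\R^6)$, and let $f$ be the solution of \eqref{VP} with this datum. After a Galilean transformation we may assume $\iint p\,f_0\,dx\,dp=0$.

\medskip\noindent{\bf Hypothesis on the Newtonian solution:} {\it For some $\gamma>0$ and some $C$, which may be large,}
\begin{equation}\label{disp}
\|\rho(t)\|_{L^\infty}\le C(1+t)^{-2-\gamma},\qquad t\ge0 .
\end{equation}

\noindent{\bf Hypothesis on the relativistic data:} {\it For all large $c$ we have $f_c(0)=f_0$, and the data for $h$ are smooth and satisfy the constraints and \eqref{gauge}. There are numbers $M=M(c)$, and constants $C_j$ independent of $c$, such that at $t=0$, for all $j\ge0$,}
\begin{equation}\label{data}
\begin{gathered}
|\nabla^j(h+2\e^2U\Id)|\le C_j\e^3\jr^{-1-j},\qquad |\nabla^j\pa_\tau h|\le C_j\e^3\jr^{-3-j},\\
|\nabla^j(h-2Mr^{-1}\Id)|\le C_j\e^2r^{-2-j}\quad (r\ge1).
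\end{gathered}
\end{equation}

Such data exist for every $f_0$ as above; see Appendix A. In the theorems we assume both hypotheses and fix $\kappa\in(0,1)$ and an integer $n\ge0$. The constants $c_0$ and $C$ may depend on these choices, but not on $c$ or $t$.

\begin{theorem}[{\bf Uniform Existence}]\label{T1}
There is $c_0$ such that for every $c\ge c_0$ the solution of \eqref{EV}, \eqref{gauge} exists and is smooth for all $t\ge0$. The spacetime is future causally geodesically complete. Moreover
\[
|h|\le Cc^{-2}(1+t)^{-1+\kappa},\qquad \rho_c\le C(1+t)^{-3},
\]
and $f_c(t)$ is supported in $\{|x|\le C(1+t),\ |p|\le C\}$.
\end{theorem}

\begin{theorem}[{\bf Newtonian Limit}]\label{T2}
For all $c\ge c_0$ and $t\ge0$, with $C^n$ norms taken on $\operatorname{supp}f_0$,
\[
\frac{\|X_c-X\|_{C^n}}{1+t}+\|V_c-V\|_{C^n}+\|P_c-P\|_{C^n}\le\frac{C}{c^2}.
\]
Furthermore, for all $x$, $p$ and $j\le n$,
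\[
|\nabla^j(\rho_c-\rho)|\le\frac{C}{c^2(1+t)^{3+j}},\qquad
\Big|g-m+\frac{2U}{c^2}\Id\Big|\le\frac{C}{c^3(1+t)^{1-\kappa}},\qquad
|f_c-f|\le\frac{C(1+t)}{c^2}.
\]
\end{theorem}

Gravity has long range, so free motion must be corrected at late times. We use the Dollard-type correction
\[
\Xi_c(t,v)=\int_1^t(1+s)\,\mathsf a_c\big(s,(1+s)v,v\big)\,ds .
\]
Let $\Xi$ be the same expression with $\mathsf a$. It is the logarithmic correction familiar from modified scattering for \eqref{VP}; see \cite{IPWW}.

\begin{theorem}[{\bf Scattering}]\label{T3}
For $c\ge c_0$ the limits
\[
V_c^+=\lim_{t\to\infty}V_c,\qquad X_c^+=\lim_{t\to\infty}\big[X_c-(1+t)V_c+\Xi_c(t,V_c^+)\big]
\]
exist uniformly on $\operatorname{supp}f_0$. So do their Newtonian counterparts $V^+$ and $X^+$, and
\[
|V_c^+-V^+|+|X_c^+-X^+|\le C/c^2 .
\]
\end{theorem}

\begin{remark}
The limit in \cite{Re} holds on a short interval independent of $c$. The limit in \cite{St} holds for small data on flat spacetime, on each $[0,T]$, with a constant depending on $T$. Here the data may be large and the constants do not depend on time. We do not treat collisions. The rate $1/c^2$ for the velocities cannot be improved; see Appendix A.
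\end{remark}

\begin{remark}
Theorem \ref{T1} does not follow from the stability theorems \cite{LT,FJS,Wa}. In units where light has speed one, our distribution function is $c\,f_0(x,c\xi)$. The supremum of $|x|^2$ times this function is invariant under the scaling symmetry of \eqref{EV}, and it is of order $c$. Each momentum derivative costs another factor $c$.
\end{remark}

\begin{remark}
The exponent $2$ in \eqref{disp} is critical for the scaling of \eqref{VP}. The hypothesis holds for small data \cite{BD}. It also holds for an arbitrary profile given a fast enough expansion, namely for $f_0(x,p-\lambda x)$ with $\lambda$ large; see Appendix B. If \eqref{disp} holds in both time directions, the theorems apply in both, and the spacetime is causally geodesically complete.
\end{remark}

The proof has to deal with three difficulties.

First, a source of size $\e^2$ acts for a time $\tau\sim1/\e$. The energy estimate therefore gives only $\pa h=O(\e)$, while the particles need $\pa h=O(\e^2)$. We recover the missing factor near the matter by an elliptic estimate of Klainerman--Sideris type \cite{KS}.

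Second, the coupling between matter and field is not small. We need a Gronwall inequality whose coefficient is integrable in time, also at top order. But at late times the gas is almost dust, and its density is one derivative rougher than its flow. The symplectic identity \eqref{poisson} regains this derivative, at the cost of a growth close to $t^{1/2}$. One scaling derivative or one translation compensates for that growth, and the elliptic estimate needs only such derivatives. Had\v zi\'c and Speck \cite{HS} used a related combination of transport derivatives and elliptic estimates for dust.

Third, Einstein's equations violate the null condition. Near the light cone we follow Lindblad and Rodnianski \cite{LR}, using Lie derivatives as in \cite{LT}. We give that argument in full, because the boosts are available to us only with a factor $\e$.

Section \ref{S3} collects linear estimates. Section \ref{S4} proves Theorem \ref{T1}, apart from a comparison with the Newtonian solution at low order. Section \ref{S5} proves that comparison and Theorems \ref{T2} and \ref{T3}. The appendices treat the constraint equations and the Newtonian flow.

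\section{Estimates independent of $c$}\label{S3}

Fix $N=n+30$ and $\delta=\kappa/1000$, and an open ball $\OO\subset\R^6$ containing $\operatorname{supp}f_0$. For a map $Y:\OO\to\R^3$ define $Y_*b$ by $\int\varphi\,Y_*b\,dy=\int_\OO\varphi(Y)\,b\,dz$. Put
\[
Y=X/R,\qquad \U=4\pi\nabla\Delta^{-1}Y_*f_0 .
\]
Then $\rho(t,Ry)=R^{-3}Y_*f_0(y)$ and $\ddot X=-R^{-2}\U(t,Y)$. We define $Y_c$ and $\U_c$ in the same way from $X_c$. Hypothesis \eqref{disp} enters only through the next lemma, which is proved in Appendix B.

\begin{lemma}\label{newt}
The family $\{Y(t)\}_{t\ge0}$ is precompact in $C^1(\overline\OO)$, and $D_zY(D_zY)^T$ is uniformly positive definite. All derivatives $(R\pa_t)^j\nabla^\alpha$ of $Y$ and $P$ on $\OO$, and of $\U$ on $\R^3$, are bounded uniformly in $t$.
\end{lemma}

\subsection{The wave equation}
Let $K_0=2+\sup(|Y|+|P|)$ and assume $\e\le1/(4K_0)$. We use the regions
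\[
D_0=\{r\le K_0R\},\qquad D=D_0\cup\{r\le3\tau/4\},\qquad D_{\rm ext}=\{r\ge\tau/2\}.
\]
If $\tau\ge4K_0$ then $D_0\subset\{r\le\tau/2\}$. As in \cite{LR}, let
\[
w=1+\jq^{3/2}\quad(q\ge0),\qquad w=1+\jq^{-2\delta}\quad(q<0).
\]
Then $C^{-1}\tau^{-2\delta}w\le\jq w'\le Cw$. On $D$ we have $w\sim1$ and $\jq\sim\sigma\sim\tau$. We write $\|\cdot\|$ for the $L^2(\R^3)$ norm, $\|\phi\|_w=\|w^{1/2}\phi\|$, and $|\phi|_{S^2}=\|\phi(\tau,r\,\cdot)\|_{L^2(S^2)}$.

The letter $Z$ denotes any of the vector fields
\[
\pa_\mu,\qquad \Omega_{ij}=x^i\pa_j-x^j\pa_i,\qquad S=\tau\pa_\tau+x\cdot\nabla,\qquad \e B_i=\e(\tau\pa_i+x^i\pa_\tau).
\]
Their structure constants are bounded. For a word $I=(Z_1,\dots,Z_k)$ we put $Z^I=Z_1\cdots Z_k$. The notation $Z^{\le k}$ inside a norm means a sum over $|I|\le k$.

Let $L=\pa_\tau+\pa_r$, $\underline L=\pa_\tau-\pa_r$ and $\pa_q=-\frac12\underline L$. Let $e_1,e_2$ be orthonormal and tangent to the spheres, and $\pb=(L,e_1,e_2)$. Then $\pa_\mu-L_\mu\pa_q$ is a bounded combination of the $\pb$, where $L_\mu=\pa_\mu q$. From $rL=S+q\pa_\tau$ and $(\tau^2-r^2)\pa_\tau=\tau S-x^iB_i$ we get
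\begin{equation}\label{vf}
\sigma|\pb\phi|\le C(|Z\phi|+|q||\pa\phi|)\ \text{ on }D_{\rm ext},\qquad R|\pa\phi|\le C|Z\phi|\ \text{ on }D .
\end{equation}
We will often use
\begin{equation}\label{int}
\int_1^\tau R^{-1+\nu}\,d\tau'\le\nu^{-1}(\tau-1)R^{-1+\nu},\qquad 0<\nu\le1 .
\end{equation}
In the next three lemmas $\phi$ is smooth and vanishes at spatial infinity.

\begin{lemma}\label{sob}
On $D_{\rm ext}$, for $j=0,1$,
\begin{align}
\sigma w^{1/2}\jq^{-1/2}|\phi|_{S^2}+\|\jq^{-1}\phi\|_{L^2(D_{\rm ext})}&\le C\|\pa\phi\|_w,\label{s1}\\
\sigma w^{1/2}\jq^{1/2}|\phi|_{S^2}&\le C(\|\phi\|_w+\|\jq\pa\phi\|_w),\label{s2}\\
\sigma w^{1/2}\jq^{j}|\phi|_{S^2}&\le C(\|\jq^j\phi\|_w+\|\jq^j\pa\phi\|_w).\label{s3}
\end{align}
\end{lemma}

\begin{proof}
For the first term in \eqref{s1}, integrate $\pa_r\phi$ from infinity and use Cauchy--Schwarz with $\int_r^\infty dr'/(r'^2w)\le Cr^{-2}\jq/w$. This bounds the second term on $q\ge0$, and also the trace on $q=0$. The one-dimensional Hardy inequality then covers $\tau/2\le r\le\tau$. For \eqref{s2} and \eqref{s3}, use the one-dimensional Sobolev inequality on $[r,r+\jq/2]$ and on $[r,r+1/2]$.
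\end{proof}

These bounds become pointwise through $|\phi|\le C|\Omega^{\le2}\phi|_{S^2}$. The next lemma is a form of the estimate in \cite{KS}. It is important that no rotation or boost appears in \eqref{near}.

\begin{lemma}\label{KSl}
We have
\begin{gather}
\|\jq\pa^2\phi\|_w\le C\big(\|\pa Z^{\le1}\phi\|_w+\|\sigma\Box\phi\|_w\big),\label{ks}\\
\|\pa^2\phi\|_{L^2(D_0)}+R^{-1}\|\pa\phi\|_{L^2(D_0)}\le C\|\Box\phi\|_{L^2(D)}+\frac C\tau\big(\|\pa\phi\|+\|\pa S\phi\|+\|\pa^2\phi\|\big).\label{near}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varrho_\mu=\pa_\mu S\phi-\pa_\mu\phi=(\tau\pa_\tau+r\pa_r)\pa_\mu\phi$. Eliminating time derivatives gives
\begin{equation}\label{ell}
\Delta\phi-\frac{r^2}{\tau^2}\pa_r^2\phi=\Box\phi+\frac{\tau\varrho_0-x^i\varrho_i}{\tau^2}.
\end{equation}
This equation is uniformly elliptic for $r\le3\tau/4$. Rescale that ball to unit size, subtract the mean of $\phi$, and apply the interior $H^2$ estimate and Sobolev's inequality. Time derivatives are recovered from $\varrho_\mu$. We obtain
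\[
\|\pa^2\phi\|_{L^2(r\le\tau/2)}+\|\pa\phi\|_{L^6(r\le\tau/2)}\le C\|\Box\phi\|_{L^2(D)}+C\tau^{-1}(\|\pa\phi\|+\|\pa S\phi\|).
\]
H\"older's inequality gives \eqref{near} for $\tau\ge4K_0$. For smaller $\tau$ it is trivial.

On $D_{\rm ext}$ we have $\pa_i\pa_j\phi=r^{-2}x^ix^j\pa_r^2\phi+O(r^{-1}|\pa\Omega^{\le1}\phi|)$. So \eqref{ell} gives $|q||\pa_r^2\phi|\le C(\tau/\sigma)^2(\sigma|\Box\phi|+|\pa\Omega^{\le1}\phi|)+C|\varrho|$. This bounds $|q||\nabla^2\phi|$ by $C(\sigma|\Box\phi|+|\pa Z^{\le1}\phi|)$. The same bound for the other derivatives follows from $\pa_\tau^2=\Delta-\Box$, from $r\pa_r\pa_\tau\phi=\varrho_0-\tau\pa_\tau^2\phi$, and from $r|e_A\pa_\tau\phi|\le C|\pa\Omega\phi|$. Since translations are among the $Z$, this proves \eqref{ks}.
\end{proof}

Let $\Box^{-1}G$ denote the solution with zero Cauchy data at $\tau=1$. Estimate \eqref{kss} below is due to Keel, Smith and Sogge \cite{KSS}.

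\begin{lemma}\label{flat}
If $\Box\phi=G=G_1+G_2$, then
\begin{gather}
\|\pa\phi(\tau)\|\le C\Big(\|\pa\phi(1)\|+\sup_{[1,\tau]}\|rG_1\|+\int_1^\tau(\|r\pa_\tau G_1\|+\|G_2\|)\,d\tau'\Big),\label{slow}\\
\|q_+^{3/4}\pa\phi(\tau)\|\le\|q_+^{3/4}\pa\phi(1)\|+\int_1^\tau\|q_+^{3/4}G\|\,d\tau',\label{out}\\
(\tau-1)\,|\Box^{-1}G(\tau,x)|\le C\int_1^\tau\|r^{-1}Z^{\le3}G\|_{L^1}\,d\tau' .\label{kss}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{slow}, differentiate the $L^2$ norm of $(\pa_\tau\phi,\nabla\phi-\nabla\Delta^{-1}G_1)$, and use the dual Hardy inequality $\|\nabla\Delta^{-1}u\|\le2\|ru\|$. For \eqref{out}, use the multiplier $q_+^{3/2}\pa_\tau\phi$. The derivative of the weight contributes with the good sign.

For \eqref{kss} use the time $s=\tau-1$, and let $G^*(s,\ell)=\sup_{|y|=\ell}|G(s,y)|$. The fundamental solution has one sign, so comparison with radial solutions gives
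\[
|\Box^{-1}G(s,x)|\le\frac1{2r}\iint_{|s'+\ell-s|\le r,\ 0\le s'\le s}\ell\,G^*(s',\ell)\,d\ell\,ds' .
\]
For $r\ge s/2$ we conclude by $W^{2,1}(S^2)\subset L^\infty(S^2)$. For $r\le s/2$, the right side is at most the largest of the integrals $\int_{s'+\ell=v,\,s'\le s}\ell G^*d\ell$ with $s/2\le v\le3s/2$. With $S'=S-\pa_\tau$ we have $|G(s',y)|\le2\int_{1/2}^1(|G|+|S'G|)(\lambda s',\lambda y)\,d\lambda$. The map $(\lambda,\ell)\mapsto\lambda(v-\ell,\ell)$ has Jacobian $\lambda v\sim s$. So each of these integrals is at most $Cs^{-1}\iint_{s'\le s}\ell\,(G^*+(S'G)^*)$, and we conclude as before.
\end{proof}

\subsection{Transport of densities}
Let $\mathcal B=\{|y|<K_0\}$ and $\Theta=(t+\e)\pa_t$. For a function $u(t,z)$ on $\OO$, or $u(t,y)$ on $\mathcal B$, define at each fixed time
\[
\|u\|_{(k)}=\sum_{j+|\alpha|\le k}\|\Theta^j\nabla^\alpha u\|_{L^2},\qquad \|u\|_*=\|u\|_{(N-1)}+\|\nabla u\|_{(N-1)} .
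\]
Thus $\|\cdot\|_*$ omits only the derivative $\Theta^N$. We have $\|u\|_{L^\infty}\le C\|u\|_{(4)}$, and $\|\cdot\|_{(k)}$ is an algebra norm for $k\ge8$.

For a spacetime function $\phi$ let $\bar\phi(t,y)=\phi(\tau,Ry)$. With $\theta=(1-\e)/R$, in these variables
\begin{gather*}
S=\Theta+\theta\,y\cdot\nabla_y,\qquad \pa_i=R^{-1}\pa_{y^i},\qquad \pa_\tau=\tau^{-1}\Theta-\e R^{-1}y\cdot\nabla_y,\\
\e B_i+(1-\e)\pa_i=\pa_{y^i}+\e R\tau^{-1}y^i\Theta-\e^2y^i\,y\cdot\nabla_y .
\end{gather*}
All coefficients are bounded on $\mathcal B$, together with their derivatives under $\Theta$ and $\nabla_y$. For small $\e$ the relations can be solved for $\Theta$ and $\nabla_y$. Hence
\begin{equation}\label{equiv}
\|\bar\phi\|_{(k)}\sim R^{-3/2}\|Z^{\le k}\phi\|_{L^2(D_0)} .
\end{equation}
Call a word $I$ \emph{regular} if $|I|<N$, or if $|I|=N$ and its first letter is $S$ or a translation. For regular words the same formulas give
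\begin{equation}\label{reg}
R^{-3/2}\|Z^I\phi\|_{L^2(D_0)}\le C\big(\|\bar\phi\|_{(N-1)}+\|\Theta\bar\phi\|_{(N-1)}+R^{-1}\|\nabla\bar\phi\|_{(N-1)}\big).
\end{equation}

\begin{lemma}\label{push}
There is $\eta\in(0,1)$ with the following property. Let $\tilde Y(t,z)$ be smooth with $\|\tilde Y-Y\|_{C^1(\OO)}\le\eta$. Let $b(t,\cdot)$ be supported in $\operatorname{supp}f_0$, and let $\varphi(t,\cdot)$ be defined on $\mathcal B$. Then
\begin{equation}\label{p1}
\|\tilde Y_*b\|_{(k)}\le C\|b\|_{(k)}\quad(k<N),\qquad \|\varphi(\tilde Y)\|_{(k)}\le C\|\varphi\|_{(k)}\quad(k\le N),
\end{equation}
where $C$ depends on $\|\tilde Y\|_{(N)}$. The same holds for the $H^k$ norms. With $C$ depending only on $\|\tilde Y\|_{(N-2)}$,
\begin{align}
\|\tilde Y_*b\|_{(N-1)}&\le C\big(\|b\|_{(N-1)}+\|b\|_{(N-3)}\|\tilde Y\|_{(N)}\big),\label{p2}\\
\|\varphi(\tilde Y)\|_*&\le C\big(\|\varphi\|_*+\|\varphi\|_{(N-2)}\|\tilde Y\|_{(N)}\big).\label{p3}
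\end{align}
\end{lemma}

\begin{proof}
Let $c_1>0$ bound the singular values of $D_zY$ from below, and take $\eta$ small compared with $c_1$. By Lemma \ref{newt}, a fixed finite family of convex sets $\OO\cap B(z_0,r_0)$ covers $\OO$, on each of which $|D\tilde Y-DY(t,z_0)|\le c_1/2$. On the slices of such a set parallel to $(\ker DY(t,z_0))^\perp$, the map $\tilde Y$ is injective, with Jacobian at least $(c_1/2)^3$. Fubini's theorem gives $\tilde Y_*1\le C$. So composition with $\tilde Y$ is bounded on every $L^p$, and by duality so is $\tilde Y_*$.

Let $A_i$ be the columns of $D\tilde Y^T(D\tilde YD\tilde Y^T)^{-1}$. Testing against $\varphi$ and integrating by parts, we find
\begin{equation}\label{deriv}
\pa_{y^i}\tilde Y_*b=\tilde Y_*\dv_z(bA_i),\qquad \Theta\tilde Y_*b=\tilde Y_*(\Theta b)-\dv_y\tilde Y_*(b\,\Theta\tilde Y).
\end{equation}
Write $\mathsf d=(\Theta,\nabla)$. A derivative of order $k$ of $\tilde Y_*b$ is therefore $\tilde Y_*$ applied to a sum of products $\mathsf d^{\alpha_0}b\prod_{l\ge1}\mathsf d^{\alpha_l}\mathsf d\tilde Y$ with $\sum_{l\ge0}|\alpha_l|\le k$. The coefficients are smooth functions of $\mathsf d\tilde Y$. Derivatives of $\varphi(\tilde Y)$ are sums of the same products, with $(\mathsf d^{\alpha_0}\varphi)(\tilde Y)$ in place of $\mathsf d^{\alpha_0}b$. In \eqref{p3} the derivative $\Theta^N\varphi$ does not occur.

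If every factor $\tilde Y$ carries at most $N-6$ derivatives, we bound all these factors in $L^\infty$ by $\|\tilde Y\|_{(N-2)}$. Otherwise $k\ge N-6$, and one factor $\tilde Y$ carries more than $N-6$ derivatives while every other factor carries at most seven. We put that one in $L^2$ and the others in $L^\infty$. This proves all the estimates.
\end{proof}

\section{Global Existence uniformly for large $c$}\label{S4}

Let $\chi$ be smooth, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. We split
\[
h=h^0+h^1,\qquad h^0=2M\chi(r/\tau)\,r^{-1}\Id .
\]
By \eqref{data}, $|M|\le C\e^2$. Hence $|\pa^jZ^Ih^0|\le C\e^2\sigma^{-1-j}$, and $\Box h^0$ is supported in $\tau/4\le r\le\tau/2$.

At $\tau=1$ the Vlasov equation for $\pa_\tau f_c$ has coefficients of size $O(\e)$. Differentiating it and \eqref{red}, we obtain by induction on the number of time derivatives
\begin{equation}\label{init}
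|\pa^\alpha h^1|\le C_\alpha\e^2\jr^{-2-|\alpha|}\qquad\text{at }\tau=1 .
\end{equation}

Write $h^I=\mathcal L_{Z_1}\cdots\mathcal L_{Z_k}h$ for the iterated Lie derivative, and likewise $h^{0,I}$, $h^{1,I}$ and $H^I$. The components of $h^I$ differ from $Z^Ih$ by a bounded combination of components of $Z^Jh$ with $|J|<|I|$. For a set of words $\mathcal I$ let
\[
E_{\mathcal I}(\tau)=\sum_{I\in\mathcal I}\Big[\sup_{[1,\tau]}\|\pa h^{1,I}\|_w+\Big(\int_1^\tau\|\pb h^{1,I}\|_{w'}^2\,d\tau'\Big)^{1/2}\Big].
\]
We write $E_k$ for the words of length at most $k$, with $E_{-1}=0$, and $E_{\rm reg}$ for the regular words. The expected size of the energy is
\[
a=\e^2\tau/R,
\]
which increases from $\e^2$ and stays below $\e$. Assume that on $0\le t\le T$
\begin{gather}
E_N+\sum_{|I|<N}\|\jq\pa^2h^{1,I}\|_w\le\A:=\Lambda aR^\delta,\label{B1}\\
\M:=\|\ddot X_c\|_*\le\Lambda R^{-3/2+\delta},\qquad \|Y_c-Y\|_{C^1(\OO)}\le\eta .\label{B2}
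\end{gather}
By \eqref{init} these bounds hold strictly at $t=0$, if $\Lambda$ is large independently of $\e$. We will choose $\Lambda$ first, and then $\e$ small.

\emph{From now on $C$ is independent of $\Lambda$. The constants $C_\Lambda$, and those implied by $\lesssim$, may depend on $\Lambda$.} None depends on $\e$ or $T$. Note that $\e^2\le\A\lesssim\e R^\delta\le\e\tau^\delta$.

\subsection{The metric}
By \eqref{B1} and Sobolev's inequality, $\|h^I\|_{L^6}+\|\pa h^I\|\lesssim\A$ for $|I|\le N$, and
\begin{equation}\label{in1}
\|\pa^2h^I\|_{L^2(D)}+\|\pa h^I\|_{L^6(D)}\lesssim\A/\tau,\qquad |I|<N .
\end{equation}
Now use \eqref{vf}, the embedding $W^{1,6}\subset L^\infty$ on balls of radius $R/2$ in $D$, and interpolation between $L^2$ and $L^6$. This gives
\begin{equation}\label{in2}
\tau^{-1}\|h^I\|_{L^\infty(D)}+\|\pa h^I\|_{L^\infty(D)}+\|\pa^2h^I\|_{L^3(D)}\lesssim\A\,\tau^{-1}R^{-1/2},\qquad |I|\le N-2 .
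\end{equation}
On $D_{\rm ext}$, Lemma \ref{sob} and \eqref{vf} give, for $|I|\le N-4$,
\begin{equation}\label{ex}
\begin{gathered}
|h^I|\lesssim\A\sigma^{-1}(1+q_-)^{1/2},\qquad \jq^{1/2}|\pa h^I|+\jq|\pa^2h^I|+\sigma|\pb\pa h^I|\lesssim\A\sigma^{-1},\\
|\pb h^I|\lesssim\e^2\sigma^{-2}+\A\sigma^{-2}\jq^{1/2}w^{-1/2}.
\end{gathered}
\end{equation}
In particular $|h^I|\lesssim\e$ everywhere for $|I|\le N-4$, so extra factors of this kind can be dropped from products.

The first bound in \eqref{ex} holds for $|h^I|_{S^2}$ for all $|I|\le N$. We use this as follows. If an undifferentiated factor in a product has order above $N-4$, the other factors have low order. We then put that factor in $L^\infty_rL^2(S^2)$ and a differentiated factor in $L^2_rL^\infty(S^2)$, which costs two rotations. So \emph{in $L^2$ estimates on $D_{\rm ext}$, undifferentiated factors of any order may be bounded as in \eqref{ex}.}

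\begin{lemma}\label{crude}
For $|I|<N$,
\[
\tau\|Z^I\NN\|_{L^2(D)}\lesssim R^{-1/2}\A^2,\qquad \|\sigma Z^I\NN\|_w\lesssim R^{-1/2}\A^2+(E_N+\e^2)^{3/2}\A^{1/2}.
\]
\end{lemma}

\begin{proof}
We must bound the products $\pa h^J\pa h^K$ and $h^J\pa^2h^K$. On $D$ we use \eqref{in1} and \eqref{in2}. The factor of lower order goes in $L^\infty$, unless it is $\pa^2h^K$, in which case we use $L^6\times L^3$.

On $D_{\rm ext}$ put $E=E_N+\e^2$. By \eqref{s1} and \eqref{s3}, $\sigma|h^J|\lesssim E(1+q_-)^{1/2}$ in the sense just explained, and $\sigma|\pa h^J|\lesssim E$ for $|J|\le N-3$. We also have $\|\jq^{1/2}\pa^2h^{1,K}\|_w\lesssim(E\A)^{1/2}$ for $|K|<N$, by Cauchy--Schwarz. Terms in which every differentiated factor is $h^0$ contribute at most $C_\Lambda\e^2E$.
\end{proof}

The energy estimate needs the structure of the equations. The fields $Z$ are affine, so $\mathcal L_Z$ commutes with $\pa$. Also $\mathcal L_Zm^{-1}=-c_Zm^{-1}$, where $c_S=2$ and $c_Z=0$ otherwise. Applying $\prod(\mathcal L_{Z_j}+c_{Z_j})$ to \eqref{red} gives
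\begin{equation}\label{comm}
\tB h^I=\sum_{|J|+|K|\le|I|,\ |K|<|I|}c_{JK}\,(H^J)^{\alpha\beta}\pa_\alpha\pa_\beta h^K+F_I+\T_I .
\end{equation}
The $c_{JK}$ are bounded, and $\T_I$ is $Z^I\T$ plus terms with shorter words. For any tensor $k$,
\begin{equation}\label{quasi}
|k^{\alpha\beta}\pa_\alpha\pa_\beta\phi-k_{LL}\pa_q^2\phi|\le C|k||\pb\pa\phi|,\qquad k_{LL}=k^{\alpha\beta}L_\alpha L_\beta .
\end{equation}

Next apply the same operator to \eqref{gauge}. With $k=\pa_qh^I$, we find that $k_{L\mu}-\frac12L_\mu\operatorname{tr}_mk$ is bounded by the right side of \eqref{wg} below. Contracting with $L$, $e_A$ and $\underline L$ gives
\begin{equation}\label{wg}
|k_{LL}|+\sum_A|k_{LA}|+\Big|\sum_Ak_{AA}\Big|\lesssim|\pb h^I|+\mathcal Q_I,\qquad \mathcal Q_I=\sum_{|J|+|K|\le|I|}|h^J||\pa h^K| .
\end{equation}
Let $\Pi k$ be the trace-free part of the projection of $k$ to the spheres. In Cartesian components $\Pi$ depends only on $x/r$, and $\Pi(L\otimes L)=0$. When $\mathcal P(k,k')$ is expanded in the frame $L,\underline L,e_A$, the products $k_{L\underline L}k'_{L\underline L}$ cancel. Every remaining term, except $-\frac12\Pi k\cdot\Pi k'$, contains one of the components in \eqref{wg}. By \eqref{weaknull} and the Leibniz rule, therefore,
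\begin{equation}\label{FI}
\begin{gathered}
|F_I|\lesssim\sum|\Pi\pa_qh^J||\Pi\pa_qh^K|+\mathcal R_I,\qquad |\Pi F_I|\lesssim\mathcal R_I,\\
\mathcal R_I=\sum_{|J|+|K|\le|I|}\big(|\pb h^J|+\mathcal Q_J\big)|\pa h^K| .
\end{gathered}
\end{equation}
The first sum runs over pairs of disjoint subwords of $I$. Put
\[
\mathcal S=\sum_{|J|\le N}\|\pb h^{1,J}\|_{w'},\qquad \beta=\e\tau^{-9/8}+\e^2R^{-9/8}.
\]
Since $a$ is increasing, \eqref{B1} and Cauchy--Schwarz on dyadic intervals give
\begin{equation}\label{errs}
\int_1^\tau\big(\beta\A+\e\tau'^{-5/8}\mathcal S\big)\,d\tau'\lesssim\e a .
\end{equation}

\begin{lemma}\label{LL}
On $D_{\rm ext}$ we have $|H^J_{LL}|\lesssim\e^2/\tau+\jq\zeta_J$, where
\[
\zeta_J\lesssim\e\tau^{-6/5}\quad(|J|\le N-4),\qquad |\zeta_J|_{S^2}\lesssim\e\tau^{-6/5}+\tau^{-3/4}\mathcal S\quad(|J|\le N).
\]
Also $|(\pa h)_{LL}|+|(\pa h)_{LA}|+|(\pa H)_{LL}|+|\pb H|\lesssim\e\tau^{-6/5}$.
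\end{lemma}

\begin{proof}
The last claim follows from \eqref{wg} and \eqref{ex}. Since $H=-h+O(h^2)$, and the quadratic terms contribute at most $C_\Lambda\A^2\sigma^{-2}\jq$, it remains to estimate $h^J_{LL}$. We have $\pa_rL=0$. So \eqref{wg} gives
\[
|h^J_{LL}|\lesssim\e^2/\sigma+\int_r^\infty\big(|\pb h^{1,J}|+\mathcal Q_J\big)\,dr' .
\]
For $|J|\le N-4$ the integrand is $\lesssim\e\tau^{2\delta}\sigma^{-2}\jq^{1/2}w^{-1/2}$. Its integral is $\lesssim\e\tau^{2\delta}(\tau^{-5/4}+\tau^{-2}q_-^{3/2})\lesssim\e\tau^{-6/5}\jq$.

For general $J$ we take the $L^2(S^2)$ norm and use Cauchy--Schwarz in $r'$. The first term contributes $\mathcal S\,(\int_r^\infty dr'/(r'^2w'))^{1/2}\lesssim\mathcal S\tau^{-3/4}\jq$. For the second, $|\mathcal Q_J|_{S^2}\lesssim\A\tau^{-1}(1+q_-)^{1/2}\sum_{|K|\le N}|\pa h^K|_{S^2}$. Its integral is $\lesssim\A^2\tau^{-3/2}\jq$.
\end{proof}

\begin{lemma}\label{sharp}
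On $D_{\rm ext}$ we have $r|\Pi\pa_qh|\lesssim\e$, and $r|\Pi\pa_qh^I|\lesssim\e\tau^{C_\Lambda\e}$ for $|I|\le N-6$.
\end{lemma}

\begin{proof}
Let $\psi_I=r\Pi\pa_qh^I$ and $\hat L=L+\frac12H_{LL}\pa_q$. We have $r\Box\phi=2L(r\pa_q\phi)+L\phi+r^{-1}\Delta_{S^2}\phi$. With \eqref{quasi} this gives
\[
|2\hat L(r\pa_q\phi)-r\tB\phi|\le C\big(|L\phi|+r^{-1}|\Omega^2\phi|+|H||\pa\phi|+r|H||\pb\pa\phi|\big).
\]
For $\phi=h^I$ the right side is $\lesssim\e\tau^{-9/8}$ by \eqref{ex}. So is $r\mathcal R_I$. For $\tau\ge4K_0$ the matter vanishes on $D_{\rm ext}$. In the sum in \eqref{comm} we use \eqref{quasi}, Lemma \ref{LL}, and $\pa_q^2=-\pa_q\pa_\tau+\frac12L\pa_q$. The result is
\[
|\hat L\psi_I|\lesssim\e\tau^{-9/8}+\frac{\e^2}{\tau}\sum_{|K|<|I|}|\psi_{(\pa_\tau,K)}| .
\]
Follow an integral curve of $\hat L$ backwards until $r=\tau/2$ or $\tau=4K_0$. There, and also for $\tau\le4K_0$, we have $|\psi_I|\lesssim\A\jq^{-1/2}\lesssim\e$. For the empty word the sum is absent, which proves the first claim. Gronwall's inequality for $\sum_{|I|\le N-6}\sup_x|\psi_I|$ proves the second.
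\end{proof}

\begin{proposition}\label{energy}
Let $\mathcal I$ be the set of regular words, or the set of all words of length at most $N$. Then
\[
E_{\mathcal I}\le CR^{\delta/8}\Big(a+\sum_{I\in\mathcal I}\int_1^\tau\|Z^I\T\|\,d\tau'\Big).
\]
\end{proposition}

\begin{proof}
\emph{The energy identity.} Let $J^\alpha=g^{\alpha\beta}\pa_\beta\phi\,\pa_\tau\phi-\frac12\delta_0^\alpha g^{\mu\nu}\pa_\mu\phi\,\pa_\nu\phi$, so that $-J^0\sim|\pa\phi|^2$. Then
\[
\pa_\alpha(wJ^\alpha)=w'L_\alpha J^\alpha+w\big(\tB\phi\,\pa_\tau\phi+\pa_\alpha H^{\alpha\beta}\pa_\beta\phi\,\pa_\tau\phi-\tfrac12\pa_\tau H^{\mu\nu}\pa_\mu\phi\,\pa_\nu\phi\big).
\]
For $H=0$ we have $L_\alpha J^\alpha=\frac12|\pb\phi|^2$. Apart from $w\tB\phi\,\pa_\tau\phi$, the terms containing $H$ are bounded by
\[
Cw\Big(\frac{|H_{LL}|}{\jq}+|(\pa H)_{LL}|+|\pb H|\Big)|\pa\phi|^2+Cw\Big(\frac{|H|}{\jq}+|\pa H|\Big)|\pb\phi||\pa\phi| .
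\]
On $D$ this is $\lesssim\e\tau^{-1}w|\pa\phi|^2$ by \eqref{in2}. On $D_{\rm ext}$ the first part has the same bound by Lemma \ref{LL}. The second part is $\lesssim\e\tau^{-1+2\delta}(w'w)^{1/2}|\pb\phi||\pa\phi|$ there. Hence, for small $\e$,
\begin{equation}\label{ei}
\frac{d}{d\tau}\int(-J^0)\,w\,dx+\frac14\|\pb\phi\|_{w'}^2\le\frac{C_\Lambda\e}{\tau}\|\pa\phi\|_w^2+\|\pa\phi\|_w\|\tB\phi\|_w .
\end{equation}

\emph{The source.} We claim that for $|I|\le N$
\begin{multline}\label{src}
\|\tB h^{1,I}\|_w\le C\|\T_I\|+C\e^2\tau^{-3/2}+\frac{C_\Lambda\e}{\tau}\Big(\|\pa h^{1,I}\|_w+\sum_{|K|<|I|}\|\pa^2h^{1,K}\|_w\Big)\\
+C_\Lambda\big(\e\tau^{-1+C_\Lambda\e}E_{|I|-1}+\beta\A+\e\tau^{-5/8}\mathcal S\big).
\end{multline}
The first two terms account for $\T_I$ and $\Box h^{0,I}$. What remains is $H\pa^2h^{0,I}$ and the nonlinear terms of \eqref{comm}. On $D$ these are $\lesssim\tau^{-1}R^{-1/2}\A^2\lesssim\beta\A$ in $L^2$, exactly as in Lemma \ref{crude}.

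On $D_{\rm ext}$ we use \eqref{quasi} and \eqref{FI}. A product with a differentiated factor $h^0$ is $\lesssim\e^2\sum_{|K|\le N}(\sigma^{-2}|\pa h^K|+\sigma^{-3}|h^K|)$. The weighted norm of this is $\lesssim\e^2\tau^{-7/4}\A$. So we may replace $h$ by $h^1$ in the differentiated factor of highest order. The following terms are left.
\begin{itemize}
\item $|\Pi\pa_qh^J||\pa h^{1,K}|$ with $|J|\le|K|$. Either $K=I$ and $J$ is empty, or $|K|<|I|$. Lemma \ref{sharp} gives the bounds $\e\tau^{-1}\|\pa h^{1,I}\|_w$ and $\e\tau^{-1+C_\Lambda\e}E_{|I|-1}$ respectively.
\item $|\pb h^J||\pa h^{1,K}|$ with $|J|\le|K|$, and the cubic terms. By \eqref{ex} their norms are $\lesssim\beta\A$.
\item $|\pb h^{1,J}||\pa h^K|$ with $|K|\le|J|$. By \eqref{ex} the norm is $\lesssim\e\tau^{-1+2\delta}\mathcal S$.
\item $|H^J||\pb\pa h^{1,K}|$ with $|K|<|I|$. By \eqref{vf} and \eqref{B1}, $\sigma\pb\pa h^{1,K}$ has weighted norm $\lesssim\A$ on $D_{\rm ext}$. So the norm of the product is $\lesssim\tau^{-3/2}\A^2\lesssim\beta\A$.
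\item $|H^J_{LL}||\pa^2h^{1,K}|$ with $|K|<|I|$. Lemma \ref{LL} gives $\e^2\tau^{-1}\|\pa^2h^{1,K}\|_w+(\beta+\tau^{-3/4}\mathcal S)\A$. Here, if $|J|>N-4$, we put $\zeta_J$ in $L^\infty_rL^2(S^2)$.
\end{itemize}
This proves \eqref{src}.

\emph{Summation.} Let $\mathcal I$ be one of the sets in the statement, with $k=N$, or the set of words of length at most $k<N$. If $|K|<k$, then $K$ and $(\pa_\mu,K)$ both belong to $\mathcal I$. Thus the third term of \eqref{src} involves only words of $\mathcal I$. We sum \eqref{ei} over $\mathcal I$, and use Gronwall's inequality and \eqref{errs}. For small $\e$,
\[
E_{\mathcal I}\le C\tau^{C_\Lambda\e}\Big(a+\sum_{I\in\mathcal I}\int_1^\tau\|Z^I\T\|\,d\tau'+E_{k-1}\int_1^\tau C_\Lambda\e\,\tau'^{-1+C_\Lambda\e}\,d\tau'\Big).
\]
Enlarging the constants $C_\Lambda$ so that they agree, we bound the last integral by $\tau^{C_\Lambda\e}$. Induction on $k$ then removes $E_{k-1}$. Finally, $\tau^{C_\Lambda\e}\le(R/\e)^{C_\Lambda\e}\le2R^{\delta/8}$ for small $\e$.
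\end{proof}

The particles feel the field $\G_c=\e^{-2}\,\overline{\pa h}$ on $\mathcal B$. By \eqref{equiv}, \eqref{in1} and H\"older's inequality,
\begin{equation}\label{Gcrude}
\|\bar h\|_{(N)}\lesssim\e,\qquad \|\G_c\|_*\lesssim R^{-3/2+\delta}.
\end{equation}
For a bound independent of $\Lambda$, apply \eqref{near} to $h^I$ with $|I|<N$. Only regular words appear on the right. By Lemma \ref{crude}, the nonlinear terms contribute at most $C_\Lambda\e a/\tau\le a/\tau$. Thus
\begin{equation}\label{Gfine}
\|\G_c\|_*\le C\e^{-2}R^{-1/2}\Big(\|Z^{\le N-1}\T\|+\frac{a+E_{\rm reg}}{\tau}\Big).
\end{equation}

\subsection{The matter}
Let $W=RV_c-X_c$. Then
\[
\dot W=R\ddot X_c,\qquad \Theta V_c=(t+\e)\ddot X_c,\qquad \Theta Y_c=(1-\theta)(V_c-Y_c)=(1-\theta)W/R .
\]
We integrate in time to estimate pure $z$ derivatives, and use these identities for the others. For $2\le k\le N$,
\begin{equation}\label{kin}
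\begin{aligned}
\|Y_c\|_{(k)}&\le C\Big(1+\int_0^t\|\ddot X_c\|_{H^k}\,dt'+(t+\e)\|\ddot X_c\|_{(k-2)}\Big),\\
\|W\|_{(k)}&\le C\Big(1+\int_0^tR\|\ddot X_c\|_{H^k}\,dt'+(t+\e)R\|\ddot X_c\|_{(k-1)}\Big).
\end{aligned}
\end{equation}
In particular \eqref{B2} gives $\|Y_c\|_{(N)}+\|V_c\|_{(N)}\lesssim1$.

The relation $\e V_c=\nabla_\xi\HH(h,\e P_c)$ can be solved smoothly for $\e P_c$. So smooth functions of $(h,\xi)$, evaluated along the flow, are smooth functions of $\upsilon=(\bar h(Y_c),\e V_c)$. By \eqref{Gcrude} and \eqref{p1}, $\|\upsilon\|_{(N)}\lesssim\e$. For small $\e$, any such function is therefore bounded in $\|\cdot\|_{(N)}$ independently of $\Lambda$. By \eqref{acc} and Liouville's theorem,
\begin{equation}\label{rep}
\ddot X_c=\Phi(\upsilon)\,\G_c(Y_c),\qquad \overline\T=\e^2R^{-3}\,Y_{c*}\big(f_0\Psi(\upsilon)\big),
\end{equation}
where $\Phi$ is a smooth matrix and $\Psi_{\mu\nu}=-16\pi(\xi_\mu\xi_\nu+\frac12g_{\mu\nu})/(\xi^0\sqrt{-\det g})$. Note that
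\begin{equation}\label{Psi}
\Psi(0)=-8\pi\Id,\qquad \Psi_{00}=-8\pi+O(|h|+|\e V_c|^2).
\end{equation}

\begin{lemma}\label{matter}
Let $\mathcal W=\|W\|_{(N)}+\|W\|_{(N-2)}\|Y_c\|_{(N)}$. With $C$ depending only on $\|Y_c\|_{(N-2)}$,
\[
\frac{\|Z^I\T\|}{C\e^2R^{-3/2}}\le
\begin{cases}
1+\|Y_c\|_{(N)},&|I|<N,\\
1+\|Y_c\|_{(N)}+R^{-1}(1+\|W\|_{(N-2)})\,\mathcal W,&I\text{ regular},\\
1+\|Y_c\|_{(N)}+(1+R^{-1}\|W\|_{(N-2)})\,\mathcal W,&|I|\le N .
\end{cases}
\]
\end{lemma}

\begin{proof}
The first case is \eqref{p2}. For the others, take Poisson brackets in $z$. Since the flow is symplectic,
\[
\{Y_c^i,W^j\}=\{X_c^i,V_c^j\}=\pa_{\xi_i}\pa_{\xi_j}\HH .
\]
This matrix is close to the identity. Its inverse $\mu_{ij}$ is a smooth function of $\upsilon$, so it involves no derivatives of the flow. For a test function $\varphi$,
\[
\int\varphi(Y_c)\{b\mu_{ij},W^j\}\,dz=-\int b\mu_{ij}\{\varphi(Y_c),W^j\}\,dz=-\int b\,(\pa_i\varphi)(Y_c)\,dz .
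\]
That is,
\begin{equation}\label{poisson}
\pa_{y^i}Y_{c*}b=Y_{c*}\{b\mu_{ij},W^j\}.
\end{equation}
Unlike \eqref{deriv}, this formula contains only first derivatives of the flow.

Let $b=f_0\Psi(\upsilon)$. By \eqref{poisson} and \eqref{p2}, $\|\nabla Y_{c*}b\|_{(N-1)}\le C\mathcal W$. Next use the second identity of \eqref{deriv}, and apply \eqref{poisson} to $b\,\Theta Y_c=(1-\theta)bW/R$. The bracket is now bilinear in $W$. In each of its derivatives we put the factor $W$ of lower order in $L^\infty$. This gives
\[
\|\Theta Y_{c*}b\|_{(N-1)}\le C\big(1+\|Y_c\|_{(N)}+R^{-1}\|W\|_{(N-2)}\mathcal W\big).
\]
The lemma follows from \eqref{equiv} and \eqref{reg}.
\end{proof}

\subsection{The continuity argument}
Let $\G=-2R^{-2}(0,\U)\otimes\Id$ be the Newtonian value of $\G_c$, so that $\ddot X=\Phi(0)\G(Y)$. The next proposition is proved in Section \ref{S5}, using only the estimates obtained so far.

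\begin{proposition}\label{compare}
Under \eqref{B1} and \eqref{B2} we have, on $[0,T]$,
\begin{gather}
\|Y_c-Y\|_{H^{N-9}}+\|P_c-P\|_{H^{N-9}}+\|V_c-V\|_{H^{N-9}}\lesssim\e^2,\label{c1}\\
\|\ddot X_c-\ddot X\|_{(0)}+\|\G_c-\G\|_{(0)}\lesssim\e R^{-7/5},\label{c2}\\
|h+2\e^2U\Id|\lesssim\e^3R^{-1+3\delta}.\label{c3}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Low order.} Suppose first that $T\ge\e$. Then each time in $[0,T]$ lies in an interval $\tau_1\le\tau\le2\tau_1$ on which the assumptions hold. On this interval $R$ varies by at most a factor $2$, and $\Theta=\pa/\pa\log\tau$. By the Rellich and Arzel\`a--Ascoli theorems, sets bounded for $\sup\|\cdot\|_{(N-1)}$ are precompact for $\sup\|\cdot\|_{(N-2)}$, the suprema being taken over this interval. Ehrling's lemma gives, for every $\nu>0$,
\[
\sup\|u\|_{(N-2)}\le\nu\sup\|u\|_{(N-1)}+C(\nu)\sup\|u\|_{(0)},
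\]
with $C(\nu)$ independent of $\tau_1$. Apply this to $\ddot X_c-\ddot X$ and $\G_c-\G$. By \eqref{B2}, \eqref{Gcrude}, \eqref{c2} and Lemma \ref{newt}, the right side is at most $C_\Lambda(\nu+C(\nu)\e)R^{-7/5}$. Choose $\nu$ small depending on $\Lambda$, and then $\e$ small. We obtain
\begin{equation}\label{low}
\|\ddot X_c\|_{(N-2)}+\|\G_c\|_{(N-2)}\le CR^{-7/5}.
\end{equation}
Put $\mathcal J=1+\int_0^tR^{1/10}\M\,dt'$. By \eqref{kin},
\begin{equation}\label{low2}
\|Y_c\|_{(N-2)}\le C,\qquad \|W\|_{(N-2)}\le CR^{3/5},\qquad \|Y_c\|_{(N)}\le C\mathcal J .
\end{equation}
If instead $T<\e$, then \eqref{low2} and $\mathcal J\le2$ follow directly from \eqref{kin} and \eqref{B2}.

\emph{Top order.} For regular $I$, Lemma \ref{matter}, \eqref{kin} and \eqref{low2} give
\[
\e^{-2}\|Z^I\T\|\le C\Big(R^{-13/10}\mathcal J+R^{-19/10}\int_0^tR\M\,dt'+(t+\e)R^{-9/10}\M\Big).
\]
The integral of each term over $[0,t]$ is at most $C(t+\e)R^{-1}\mathcal J(t)$. For the second term this is clear when $t\le1$, and follows from Fubini's theorem when $t\ge1$. For the third it holds because $(t+\e)/R$ is increasing. Since $d\tau=dt/\e$ and $t+\e=\e\tau$, we get $\int_1^\tau\|Z^I\T\|\,d\tau'\le Ca\mathcal J$.

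Proposition \ref{energy} now gives $E_{\rm reg}\le CaR^{\delta/8}\mathcal J$. Then \eqref{Gfine} and the first case of Lemma \ref{matter} give
\begin{equation}\label{GJ}
\|\G_c\|_*\le CR^{-3/2+\delta/8}\mathcal J .
\end{equation}
By \eqref{rep} and \eqref{p3},
\begin{equation}\label{MJ}
\M\le C\big(\|\G_c\|_*+\|\G_c\|_{(N-2)}\mathcal J\big).
\end{equation}
If $T\ge\e$, these two bounds and \eqref{low} yield $\dot{\mathcal J}\le CR^{-13/10}\mathcal J$. The constant is large, but the coefficient is integrable. So $\mathcal J\le C$ in both cases. Returning to \eqref{GJ} and \eqref{MJ}, we find
\begin{equation}\label{Mfinal}
\M\le CR^{-3/2+\delta/8}.
\end{equation}

\emph{The remaining norms.} By \eqref{kin} and \eqref{Mfinal}, $\|Y_c\|_{(N)}\le C$ and $\|W\|_{(N)}\le CR^{1/2+\delta/8}$. Lemma \ref{matter} gives
\[
\|Z^{\le N-1}\T\|\le C\e^2R^{-3/2},\qquad \|Z^{\le N}\T\|\le C\e^2R^{-1+\delta/8}.
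\]
By \eqref{int} and Proposition \ref{energy}, $E_N\le CaR^{\delta/4}$. For $|I|<N$, \eqref{ks} and Lemma \ref{crude} then give
\[
\|\jq\pa^2h^{1,I}\|_w\le CaR^{\delta/4}+C_\Lambda\e aR^{7\delta/8}.
\]
Take $\Lambda$ large compared with the constants $C$, and then $\e$ small. Together with \eqref{Mfinal} and \eqref{c1}, this improves \eqref{B1} and \eqref{B2} by a factor $2$.

These bounds control the quantities in the continuation criterion. For $f_c$ this is because $f_c=f_0\circ(X_c,P_c)^{-1}$ and the flow preserves volume. So the solution is global, and all the estimates above hold for all time. The bounds in the theorem follow from \eqref{c3}, \eqref{c1} and $Y_{c*}1\le C$.

\emph{Completeness.} Here constants may depend on $c$ and on the geodesic. Parametrize a future causal geodesic by $\tau$, with tangent $u$ and affine momentum $\xi=\xi^0u$. Then $|u|\le3$, $-\xi_0\sim\xi^0$, and
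\[
\Big|\frac{d}{d\tau}\log(-\xi_0)\Big|\le C|(\pa_\tau h)(u,u)| .
\]
Let $q'=dq/d\tau$ and write $u=(1+q'/2)L-(q'/2)\underline L+u^\perp$. Causality gives $2q'+q'^2+|u^\perp|^2\le C_1|h|$. Hence $|q'|+|u^\perp|^2\le C(C_1|h|-q')$. By Lemma \ref{LL}, \eqref{ex} and \eqref{in2},
\[
|(\pa_\tau h)(u,u)|\le C\tau^{-6/5}+C\tau^{-1+\delta}\jq^{-1/2}(C_1|h|-q').
\]
We have $|h|\le C\tau^{-1/2+\delta}$. Also $\jq^{-1/2}q'$ is the derivative of a function that is $O(\tau^{1/2})$. An integration by parts shows that the right side has a bounded integral. Thus $\xi^0$ is bounded, the geodesic reaches every $\tau$, and its affine length $\int d\tau/\xi^0$ is infinite.
\end{proof}

\section{Global Newtonian Limit as $c\to\infty$}\label{S5}

In this section we may lose derivatives, and constants may depend on $\Lambda$.

\begin{proof}[Proof of Proposition \ref{compare}]
Let $j_c=X_{c*}(f_0V_c)$ and $U_c=-|x|^{-1}*\rho_c$. Then
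\begin{equation}\label{cons}
\pa_t\rho_c=-\dv j_c,\qquad \pa_tj_c=X_{c*}(f_0\ddot X_c)-\dv X_{c*}(f_0V_c\otimes V_c).
\end{equation}
Write $\T=-8\pi\e^2\rho_c\Id+\T'$. All these densities are supported in $D_0$. By \eqref{p1}, \eqref{B2} and \eqref{Psi},
\begin{equation}\label{mom}
\|\bar\rho_c\|_{(N-1)}+\|\bar j_c\|_{(N-1)}+R\|\overline{\pa_tj_c}\|_{(N-2)}+\e^{-3}\|\overline{\T'}\|_{(N-1)}\lesssim R^{-3}.
\end{equation}

\emph{Step 1: the energy below top order is of size $\e^2$.} For $|I|\le N-2$, $\Box Z^Ih^1$ is a bounded combination of the terms $Z^J(\T+\NN-\Box h^0)$ with $|J|\le|I|$. We apply \eqref{slow}, letting $G_1$ consist of the terms $\e^2Z^J\rho_c$.

The commutator of any $Z$ with $\pa_\tau$ or $\e\nabla$ is a bounded combination of $\pa_\tau$ and $\e\nabla$. So \eqref{cons} and \eqref{mom} give $\|rG_1\|\lesssim\e^2$ and $\|r\pa_\tau G_1\|\lesssim\e^3R^{-3/2}$. For the other terms, \eqref{mom} and Lemma \ref{crude} give
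\[
\|Z^J\T'\|\lesssim\e^3R^{-3/2},\qquad \|Z^J\Box h^0\|\lesssim\e^2\tau^{-3/2},\qquad \|Z^J\NN\|_w\lesssim\A^2/\tau\lesssim\e^3R^{-1+2\delta}.
\]
We also apply \eqref{out}, where the matter contributes only for $\tau\le4K_0$. Since $d\tau=dt/\e$, the result is
\begin{equation}\label{E2}
\|\pa Z^Ih^1\|_w\lesssim\e^2R^{2\delta},\qquad |I|\le N-2 .
\end{equation}

\emph{Step 2: pointwise bounds.} For $|I|\le N-2$ we claim that
\begin{equation}\label{N1}
\|r^{-1}Z^I\NN\|_{L^1}\lesssim\e^2R^{2\delta}\A/\tau\lesssim\e^4R^{-1+3\delta}.
\end{equation}
On $D$ we bound the integral by sums of $\|r^{-1}h^J\|\|\pa^2h^K\|_{L^2(D)}$ and $\|\pa h^J\|\|r^{-1}\pa h^K\|_{L^2(D)}$, and use Hardy's inequality, \eqref{in1} and \eqref{E2}. On $D_{\rm ext}$ we bound it by sums of $\tau^{-1}\|\jq^{-1}h^J\|_{L^2(D_{\rm ext})}\|\jq\pa^2h^K\|$ and $\tau^{-1}\|\pa h^J\|\|\pa h^K\|$, and use \eqref{s1}, \eqref{B1} and \eqref{E2}. This proves \eqref{N1}.

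Next we record a linear estimate. For $R'\ge1$, the mean of $(R'+|y|)^{-2}$ over any sphere of radius $\ell$ is at most
\begin{equation}\label{mean}
C(R'+\ell)^{-2}\log(2+\ell).
\end{equation}
By Kirchhoff's formula, a free wave with $|\phi|+\jr|\pa\phi|\le\jr^{-1}$ at $\tau=1$ is therefore $O(\tau^{-1}\log(1+\tau))$, and hence $O(R^{-1+\delta})$. Combine this with \eqref{kss} and \eqref{int}. We find that $|Z^{\le k}\phi|\lesssim\lambda R^{-1+3\delta}$ everywhere, provided that
\[
|\pa^\alpha\phi|\lesssim\lambda\jr^{-1-|\alpha|}\ \text{ at }\tau=1\ \ (|\alpha|\le k+1),\qquad \|r^{-1}Z^{\le k+3}\Box\phi\|_{L^1}\lesssim\lambda R^{-1+3\delta}.
\]
For $u$ supported in $D_0$ we have $\|r^{-1}Z^{\le k}u\|_{L^1}\le CR^2\|\bar u\|_{(k)}$. So \eqref{init}, \eqref{mom} and \eqref{N1} give
\begin{equation}\label{hpt}
|Z^{\le N-5}h|\lesssim\e^2R^{-1+3\delta}.
\end{equation}
By \eqref{Psi} and \eqref{p1} this implies $\|\overline{\T'_{00}}\|_{(N-5)}\lesssim\e^4R^{-3}$.

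Now apply the linear estimate to $k'=\Box^{-1}(\NN+\T')$. Its derivatives at $\tau=1$ are determined by those of the source, and there $|\pa^\alpha\NN|\le C_\alpha\e^4\jr^{-4-|\alpha|}$. We obtain
\begin{equation}\label{k1}
|Z^{\le N-8}k'|\lesssim\e^3R^{-1+3\delta},\qquad |Z^{\le N-8}k'_{00}|\lesssim\e^4R^{-1+3\delta}.
\end{equation}

\emph{Step 3: retardation.} Since $\Box U_c=4\pi\rho_c-\e^2\pa_t^2U_c$, we can write
\[
k:=h+2\e^2U_c\Id=k'+k''+k''',\qquad k'''=-2\e^4\,\Id\,\Box^{-1}\pa_t^2U_c ,
\]
where $k''$ is the free wave with the Cauchy data of $k$. By \eqref{cons} and \eqref{mom},
\begin{equation}\label{Ut}
|\nabla^j\pa_tU_c|+R|\nabla^j\pa_t^2U_c|\lesssim(R+r)^{-2-j},\qquad j\le N-5 .
\end{equation}
Since $U_c(0)=U(0)$, \eqref{data} and \eqref{Ut} give $|\pa^\alpha k''|\lesssim\e^3\jr^{-1-|\alpha|}$ at $\tau=1$, for $|\alpha|\le N-5$. Hence $|k''|\lesssim\e^3R^{-1+\delta}$. Writing $R'=R(\tau')$, Kirchhoff's formula and \eqref{mean} give
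\[
|k'''|\lesssim\e^4\int_1^\tau\frac{\log(1+\tau)\,d\tau'}{R'(1+\tau-\tau')}\lesssim\e^4R^{-1+\delta}\log^2(1+\tau).
\]
Here we split the integral at $\tau'=\tau/2$ and used \eqref{int}. As $\tau\le R/\e$, we conclude that
\begin{equation}\label{kall}
|k|\lesssim\e^3R^{-1+3\delta}\quad\text{everywhere}.
\end{equation}

On $D_0$ we need derivatives, and we cannot afford $\log\tau$. Let $x\in D_0$ and $|y-x|=\ell=\tau-\tau'$. Then $R=R'+\e\ell$ and $\ell\le|y|+K_0R$, so $R+\ell\le C(R'+|y|)$. Kirchhoff's formula now gives on $D_0$, for $1\le j\le N-8$,
\begin{equation}\label{k2}
|\pa^jk''|\lesssim\e^3\tau^{-1-j},\qquad |\nabla^jk'''|\lesssim\e^4\int_1^\tau\frac{d\tau'}{R'(R+\ell)^{1+j}}\lesssim\e^4R^{-1-j+\delta}.
\end{equation}
Note that $h_{0i}=k'_{0i}+k''_{0i}$. By \eqref{hpt}, \eqref{k1}, \eqref{kall} and \eqref{k2}, in the norm of $C^{N-9}(\mathcal B)$,
\begin{equation}\label{nz}
\begin{gathered}
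\|\bar h\|+R\|\overline{\nabla h}\|+\tau\|\overline{\pa_\tau h}\|\lesssim\e^2R^{-1+3\delta},\\
\|\bar h_{0i}\|+R\|\overline{\nabla h_{0i}}\|+\tau\|\overline{\pa_\tau h_{0i}}\|\lesssim\e^3R^{-1+3\delta},\\
\big\|\tfrac12\e^{-2}\,\overline{\nabla h_{00}}+R^{-2}\U_c\big\|\lesssim\e^2R^{-2+3\delta}+\e\tau^{-2}.
\end{gathered}
\end{equation}

\emph{Step 4: the characteristics.} Let $s=N-9$. The momentum $P_c$ is bounded in $H^s(\OO)$, because $\e P_c$ is a smooth function of $\upsilon$ that vanishes at $0$. Hamilton's equations read $V_c=\e^{-1}\nabla_\xi\HH$ and $\dot P_c=-\e^{-2}\pa_h\HH\cdot\nabla h$. By \eqref{ham}, \eqref{nz} and \eqref{p1},
\begin{equation}\label{hameq}
\|V_c-P_c\|_{H^s}\lesssim\e^2,\qquad \|\dot P_c+R^{-2}\U_c(Y_c)\|_{H^s}\lesssim\e^2R^{-2+3\delta}+\e\tau^{-2}.
\end{equation}
The last expression has integral $O(\e^2)$ over $0\le t<\infty$.

We compare the two fields by interpolating the flows, as in Loeper's uniqueness proof \cite{Lo}. With $Y^\lambda=Y+\lambda(Y_c-Y)$,
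\begin{equation}\label{loeper}
Y_{c*}f_0-Y_*f_0=-\dv\int_0^1Y^\lambda_*\big(f_0\,(Y_c-Y)\big)\,d\lambda .
\end{equation}
Lemma \ref{push} applies to each $Y^\lambda$, and $\nabla\Delta^{-1}\dv$ is bounded on $H^s$. Hence $\|\U_c-\U\|_{H^s}\lesssim\|Y_c-Y\|_{H^s}$. By \eqref{p1} and the smoothness of $\U$, the same bound holds for $\U_c(Y_c)-\U(Y)$.

Let $d(t)=\sup_{[0,t]}\|P_c-P\|_{H^s}$. Since $Y_c-Y=R^{-1}\int_0^t(V_c-P)\,dt'$, we have $\|Y_c-Y\|_{H^s}\lesssim d+\e^2$. So \eqref{hameq} gives
\[
d(t)\lesssim\e^2+\int_0^tR^{-2}d\,dt' .
\]
Gronwall's inequality proves \eqref{c1}. By \eqref{loeper}, also
\begin{equation}\label{dens}
\|Y_{c*}f_0-Y_*f_0\|_{H^{s-1}}+\|\U_c-\U\|_{H^s}\lesssim\e^2 .
\end{equation}
Thus $|U_c-U|\lesssim\e^2/R$, and \eqref{kall} gives \eqref{c3}.

It remains to prove \eqref{c2}. The energy inequality and \eqref{Ut} give $\|\pa k''\|+\|\pa k'''\|\lesssim\e^3$. With \eqref{k1} this yields $\|\overline{\pa k}\|_{(0)}\lesssim\e^3R^{-3/2}$. Now $\G_c=\e^{-2}\overline{\pa k}-2\,\overline{\pa U_c}\otimes\Id$. So \eqref{Ut} and \eqref{dens} give the bound for $\G_c-\G$. The bound for $\ddot X_c-\ddot X$ then follows from \eqref{rep}, \eqref{c1} and $|\upsilon|\lesssim\e$.
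\end{proof}

This completes the proof of Theorem \ref{T1}. The number $\Lambda$ is now fixed, and the estimates of this section hold for all $t\ge0$.

\begin{proof}[Proof of Theorem \ref{T2}]
The bounds for the flow, the density and the metric follow from \eqref{c1}, \eqref{dens} and \eqref{c3}, by Sobolev embedding. Since the flow is symplectic,
\[
(\nabla_xf_c)(t,X_c,P_c)=\{f_0,P_c\},\qquad (\nabla_pf_c)(t,X_c,P_c)=\{X_c,f_0\}.
\]
Hence $|\nabla_xf_c|\le C$ and $|\nabla_pf_c|\le CR$, and the same holds for $f$. For $z\in\operatorname{supp}f_0$ we have $f_c(t,X_c,P_c)=f(t,X,P)$. So \eqref{c1} gives $|f_c-f|\le C\e^2R$ at both $(X_c,P_c)$ and $(X,P)$. At all other points both functions vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\mathcal F_c(t,y,v)=\mathsf a_c(t,Ry,v)$ and $\mathcal F(t,y,v)=-R^{-2}\U(t,y)$. Expanding \eqref{acc} gives
\[
\mathsf a_c^i=\e^{-2}\big(\tfrac12\pa_ih_{00}-\pa_\tau h_{0i}\big)+\e^{-1}O\Big(|\pa_\tau h|+\sum_j|\nabla h_{0j}|\Big)+O\big((1+\e^{-2}|h|)|\pa h|\big),
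\]
with smooth coefficients. For $t\ge1$ we have $\tau\sim R/\e$. So \eqref{nz} and \eqref{dens} give
\begin{equation}\label{Fc}
\|\mathcal F_c-\mathcal F\|_{C^2(\mathcal B\times\mathcal B)}\le C\e^2R^{-2+3\delta},\qquad \|\mathcal F\|_{C^2(\mathcal B\times\mathcal B)}\le CR^{-2}.
\end{equation}
With \eqref{c1}, this shows that $|\ddot X_c-\ddot X|\le C\e^2R^{-2+3\delta}$ for $t\ge1$. Hence $V_c^+$ and $V^+$ exist, and $|V_c^+-V^+|\le C\e^2$.

Let $\omega_c=(Y_c-V_c^+,V_c-V_c^+)$, and define $\omega$ likewise. We have $V_c^+-V_c=\int_t^\infty\ddot X_c\,dt'$, $V_c-Y_c=W/R$ and $\dot W=R\ddot X_c$. Therefore
\[
|\omega_c|+|\omega|\le CR^{-1+3\delta},\qquad |\omega_c-\omega|\le C\e^2R^{-1+3\delta}.
\]
Finally,
\[
\frac{d}{dt}\big[X_c-RV_c+\Xi_c(t,V_c^+)\big]=-R\int_0^1D\mathcal F_c\big(t,(V_c^+,V_c^+)+\lambda\omega_c\big)\,d\lambda\cdot\omega_c .
\]
By \eqref{Fc} the right side is $O(R^{-2+6\delta})$, and it differs from its Newtonian counterpart by $O(\e^2R^{-2+6\delta})$. We integrate over $[1,\infty)$, and use \eqref{c1} at $t=1$.
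\end{proof}

\section*{Appendix A: Solutions of the constraint equations}

We construct data satisfying \eqref{data} by the conformal method of Lichnerowicz and York; compare \cite[Section 7]{Re}. In this appendix each derivative of an $O(\cdot)$ term gains a factor $\jr^{-1}$. Let
\[
\Delta\zeta+\tfrac13\nabla\dv\zeta=8\pi\e^3\int p\,f_0\,dp,\qquad A_{ij}=\pa_i\zeta_j+\pa_j\zeta_i-\tfrac23\delta_{ij}\dv\zeta .
\]
The fundamental solution is homogeneous of degree $-1$, and the source has integral zero. So $A=O(\e^3\jr^{-3})$.

Take the spatial metric $\psi^4dx^2$ and the second fundamental form $\psi^{-2}A$. The momentum density is $\e^3\psi^{-6}\int pf_0\,dp$, so the momentum constraint holds for every $\psi>0$. The Hamiltonian constraint is
\[
\Delta\psi=-\tfrac18\psi^{-7}|A|^2-2\pi\e^2\psi^{-1}\int f_0\sqrt{1+\e^2\psi^{-4}|p|^2}\,dp .
\]
On $\|\psi-1\|_{L^\infty}\le\frac12$, the right side and its derivative in $\psi$ are bounded by $C\e^2\jr^{-6}$. For small $\e$ the contraction principle gives a solution with $\psi\to1$ at infinity. By elliptic estimates on dyadic annuli, $\psi$ is smooth and the right side equals $-2\pi\e^2\rho(0)+O(\e^4\jr^{-6})$. Expanding the Newtonian kernel, we find a number $M$ such that
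\[
\psi=1-\tfrac12\e^2U(0)+O(\e^4\jr^{-1}),\qquad \psi=1+\frac{M}{2r}+O(\e^2r^{-2})\quad(r\ge1).
\]
Now set
\[
g=-\psi^{-4}d\tau^2+\psi^4dx^2,\qquad \pa_\tau g_{0\mu}=0,\qquad \pa_\tau g_{ij}=-2\psi^{-4}A_{ij}.
\]
Then \eqref{data} holds. We have $\sqrt{-\det g}\,g^{ij}=\delta^{ij}$, and $A$ is trace-free. So $\pa_\mu(\sqrt{-\det g}\,g^{\mu\nu})=0$, which is \eqref{gauge}.

For these data $V_c(0)-V(0)=\e^2(3U-\frac12|p|^2)\,p+O(\e^4)$. Since $U\le0$, the rate for the velocities in Theorem \ref{T2} is attained whenever $f_0\not\equiv0$.

\section*{Appendix B: Dispersing solutions of the Vlasov--Poisson system}

\begin{proof}[Proof of Lemma \ref{newt}]
By \eqref{disp}, $\|\nabla U\|_{L^\infty}\le C\|\rho\|_{L^1}^{1/3}\|\rho\|_{L^\infty}^{2/3}\le CR^{-4/3}$. So $P$ and $Y$ are bounded on $\OO$. Let
\[
\mathcal K(t)=\int_0^tR\,\|\nabla^2U\|_{L^\infty}\,dt' .
\]
The variational equation gives $|D_zP|+|D_zY|\le Ce^{\mathcal K}$. Since $\nabla_xf=\{f_0,P\}$ along the flow, also $|\nabla\rho|\le Ce^{\mathcal K}$. The support of $\rho$ has diameter $O(R)$. Splitting the singular integral at a radius $d\le1$ therefore gives
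\[
\|\nabla^2U\|_{L^\infty}\le Cd\,\|\nabla\rho\|_{L^\infty}+C\big(1+\log(R/d)\big)\|\rho\|_{L^\infty}.
\]
With $d=R^{-3}e^{-\mathcal K}$ we get $\dot{\mathcal K}\le CR^{-2}+CR^{-1-\gamma}(1+\log R+\mathcal K)$. Hence $\mathcal K$ is bounded. It follows that $P(t)$, and then $Y(t)$, converge in $C^1(\overline\OO)$ as $t\to\infty$. This proves precompactness.

Choose $t_0$ with $\mathcal K(\infty)-\mathcal K(t_0)\le\frac14$. Let $\mathsf J$ be the $3\times3$ matrix solving $\ddot{\mathsf J}=-\nabla^2U(t,X)\mathsf J$, with $\mathsf J(t_0)=(1+t_0)\mathrm{Id}$ and $\dot{\mathsf J}(t_0)=\mathrm{Id}$. Then
\[
\sup_{t\ge t_0}|\mathsf J/R-\mathrm{Id}|\le\sup_{t\ge t_0}|\dot{\mathsf J}-\mathrm{Id}|\le\tfrac14\sup_{t\ge t_0}|\mathsf J/R| ,
\]
so $|\mathsf J/R-\mathrm{Id}|\le\frac13$ for $t\ge t_0$. The flow at time $t_0$ is a diffeomorphism. Hence $\mathsf J/R=D_zY\,\mathsf B(z)$ for a bounded $6\times3$ matrix $\mathsf B$ independent of $t$. This bounds $D_zY(D_zY)^T$ from below for $t\ge t_0$. For $t\le t_0$ the bound follows by compactness.

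The $L^p$ bounds in the proof of Lemma \ref{push}, and \eqref{deriv}, use only these two facts. Apply the Gagliardo--Nirenberg inequalities to the products listed in that proof, with $z$ derivatives only. Since $D_zY$ is bounded, we obtain for every $k\ge1$
\begin{gather*}
\|\nabla\U\|_{H^{k-1}}\le C\|Y_*f_0\|_{H^{k-1}}\le C_k(1+\|Y\|_{H^k}),\\
\|\U(Y)\|_{H^k}\le C_k(1+\|\nabla\U\|_{L^\infty})(1+\|Y\|_{H^k}).
\end{gather*}
Now $\dot P=-R^{-2}\U(Y)$, and $R^{-2}\|\nabla\U\|_{L^\infty}=\dot{\mathcal K}$ is integrable. Also $\|Y\|_{H^k}\le C+\sup_{[0,t]}\|P\|_{H^k}$. Gronwall's inequality bounds $Y$ and $P$ in every $H^k$, and hence bounds all spatial derivatives of $\U$. Derivatives in time follow by induction from $R\pa_tY=P-Y$, $R\pa_tP=-R^{-1}\U(Y)$, and \eqref{deriv} with $R\pa_t$ in place of $\Theta$.
\end{proof}

\noindent{\it Example.} Let $0\le f_0\in C_c^\infty(\R^6)$ be arbitrary, and take the datum $f_0(x,p-\lambda x)$. Label the particles by $z=(x,p)\in\OO$, with initial velocity $p+\lambda x$. Use the time $s=\lambda t$, and now put $Y=X/(1+s)$. Then
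\[
X(0)=x,\qquad \pa_sX(0)=x+p/\lambda,\qquad \pa_s^2X=-\lambda^{-2}(1+s)^{-2}\U(Y).
\]
While $Y$ is close in $H^5(\OO)$ to the projection $z\mapsto x$, the estimates in the last paragraph of the proof apply and bound $\U(Y)$ in $H^5$. For large $\lambda$, a continuity argument gives $\|Y-x\|_{H^5}\le C/\lambda$ for all $s\ge0$. Thus $\rho\le C(1+\lambda t)^{-3}$, and \eqref{disp} holds.

\end{document}
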